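\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{note}{Note}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Wendel's theorem for arbitrary convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a log-concave random vector in $\R^n$, for instance a uniform point of a convex body. We show that the number of independent copies of $X$ needed for their convex hull to contain a given point $x$ is
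\[
(1+o(1))\,\frac{n}{D(x)},\qquad D(x):=\inf_{v\in\R^n}\E\big(\Gamma+\ip{v}{X-x}\big)_+^2 ,
\]
where $\Gamma$ is an independent standard normal variable. This holds uniformly in the law of $X$, provided $D(x)\ge n^{-c}$. The maximum of $D$ is $1/2$, and it is attained only at the centroid. Thus Wendel's threshold $2n$ holds at the centroid of every convex body, with none of the loss that occurs in Gr\"unbaum's inequality. We also show that a random simplex contains the centroid with probability $2^{-n-o(n)}$, and that the Donoho--Tanner threshold for the faces of a random polytope is the same in all convex bodies. These results follow from a formula for the distance from a point to the image of a convex set under a matrix with independent log-concave columns.
\end{abstract}

\maketitle

\section{Introduction}

How far can the centroid of a convex body replace a centre of symmetry? The classical answer is due to Gr\"unbaum \cite{G}. Let $K\subset\R^n$ be a convex body with centroid at the origin $o$, and write $\theta^+:=\{x:\ip{x}{\theta}\ge0\}$. Then
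\begin{equation}\label{grunbaum}
\frac{\vol_n(K\cap\theta^+)}{\vol_n(K)}\ge\Big(\frac n{n+1}\Big)^n>\frac1e\qquad\text{for all }\theta\in S^{n-1}.
\end{equation}
Myroshnychenko, Stephen, and Zhang \cite{MSZ} proved that for every $k$-dimensional subspace $E$ and every $\theta\in E\cap S^{n-1}$,
\begin{equation}\label{sections}
\frac{\vol_k(K\cap E\cap\theta^+)}{\vol_k(K\cap E)}\ge\Big(\frac k{n+1}\Big)^k .
\end{equation}
Both bounds are attained, while a symmetric body gives $1/2$ in each. So symmetry cannot be dropped here without loss. For other statements it can; a recent example is the centred logarithmic Brunn--Minkowski inequality \cite{LSX}.

A second classical consequence of symmetry concerns all halfspaces at once. Let $X_1,\dots,X_N$ be independent uniform points of $K$, and put $P_N:=\conv(X_1,\dots,X_N)$. The origin is interior to $P_N$ exactly when no halfspace $\theta^+$ contains all of the points. If $K=-K$, Wendel's theorem \cite{W} gives
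\begin{equation}\label{wendel}
\PP(o\in P_N)=2^{1-N}\sum_{i=n}^{N-1}\binom{N-1}{i}.
\end{equation}
This probability passes from nearly $0$ to nearly $1$ at $N=2n$, and it equals $2^{-n}$ when $N=n+1$. Wagner and Welzl \cite{WW} showed that \eqref{wendel} is an upper bound for every distribution with a density.

Without symmetry, the general lower bounds go through halfspaces. Let $\alpha(x)$ be the least probability of a halfspace containing $x$, and let $N(x)$ be the least $N$ with $\PP(x\in P_N)\ge1/2$. Hayakawa, Lyons, and Oberhauser \cite{HLO} proved that $1/2\le\alpha(x)N(x)\le3n+1$. With \eqref{grunbaum}, this places $N(o)$ between $2n$ and $e(3n+1)$. What is its true value, and what is the value of $N(x)$ at other points?

We answer both questions up to a factor $1+o(1)$. Let $X$ have the law of the $X_j$, let $\Gamma$ be an independent standard normal variable, and define
\begin{equation}\label{D}
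D(x):=\inf_{v\in\R^n}\E\big(\Gamma+\ip{v}{X-x}\big)_+^2 .
\end{equation}
Theorem \ref{threshold} states that the event $x\in P_N$ has a sharp threshold at
\[
N=\big(1+O(n^{-c})\big)\frac n{D(x)}
\]
whenever $D(x)\ge n^{-c}$. Here $c>0$ is an absolute constant, and $X$ may be any log-concave random vector. By Jensen's inequality, $D(o)=1/2$. Hence
\[
N(o)=2n+O(n^{1-c})\qquad\text{for every convex body with centroid }o .
\]
The same happens for sections. The two sides of $K\cap E$ in \eqref{sections} may have very different volumes, yet $P_N$ reaches both of them at $N\sim2(n-k)$; see Corollary \ref{cor-sec}. The exponential rate of \eqref{wendel} at $N=n+1$ also survives; see Corollary \ref{cor-simplex}.

A related question is whether $k$ of the points span a face of $P_N$, when $k$, $n$, and $N$ are proportional. For Gaussian points there is a sharp threshold, found by Vershik and Sporyshev \cite{VS} and Donoho and Tanner \cite{DT1}. Donoho and Tanner \cite{DT2} conjectured that such thresholds are universal. Universality was proved for matrices with independent entries in \cite{BLM} and \cite{OT}. For log-concave points, neighbourliness was established in \cite{ALPT}, with unspecified constants. Theorem \ref{faces} shows that the Gaussian threshold holds in every convex body.

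Our main result, Theorem \ref{main}, lies behind all of these statements. It determines the distance from a point $y$ to $AB$, where $B$ is any convex set and $A$ is a matrix with independent isotropic log-concave columns. The closest earlier result is that of Oymak and Tropp \cite{OT}, who treat $y=o$ and independent entries. Dependent entries are allowed in \cite{DSL}, which assumes random signs, and in \cite{MS}, which assumes that all relevant one dimensional marginals are nearly Gaussian. Neither assumption is available to us. The extremal bodies in \eqref{grunbaum} have marginals that are nearly exponential, and for $x\neq o$ such marginals do affect \eqref{D}. An expression of the same shape as \eqref{D}, with the infimum taken over two parameters, was found by Cand\`es and Sur \cite{CS} for logistic regression with Gaussian covariates.

The proof smooths the minimum and replaces the columns by Gaussian ones, as in \cite{KM,OT}. The new step is to split off a single deterministic direction $v$, in which the columns are left unchanged. We then recentre the remainder at every point of the interpolation, in the spirit of the adaptive interpolation of \cite{BM}. After this recentring, the Poincar\'e inequality alone forces the remainder to behave as in the Gaussian case.

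Section 2 contains Theorem \ref{main} and its proof. We apply it to points and sections in Section 3, and to faces in Section 4.

\section{Random Images of Convex Sets}

A random vector is \emph{log-concave} if it has a log-concave density. It is \emph{isotropic} if its mean is zero and its covariance is the identity. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ and $\|\cdot\|_{\HS}$ for the operator and Hilbert--Schmidt norms, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Absolute constants are denoted by $C$ and $c'$, and may change from line to line.

Let $A$ be an $n\times N$ matrix whose columns $X_1,\dots,X_N$ are independent, isotropic, and log-concave. Let $g$ be a standard Gaussian vector in $\R^N$, independent of $A$. For a nonempty compact convex set $B\subset B_2^N$ and a point $y\in\R^n$, define
\begin{align*}
\Psi(v,\sigma)&:=\E\min_{b\in B}\Big\{\ip{v}{Ab-y}+\sigma\big(\sqrt n\,|b|+\ip gb\big)\Big\},\qquad v\in\R^n,\ \sigma\ge0,\\
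\Delta(B,y)&:=\max\big\{\Psi(v,\sigma):\ |v|^2+\sigma^2\le1\big\}.
\end{align*}
The function $\Psi$ is positively homogeneous, and each of its values involves only one marginal of each column.

\begin{thm}\label{main}
There are absolute constants $c_0>0$ and $n_0$ with the following property. If $n\ge n_0$, $n\le N\le n^{1+c_0}$, and $|y|^2\le n^{1+c_0}$, then
\[
\big|\dist(y,AB)-\Delta(B,y)\big|\le n^{1/2-c_0}
\]
with probability at least $1-\exp(-n^{1/3})$.
\end{thm}

When $y=o$, Jensen's inequality gives $\Psi(v,\sigma)\le\Psi(o,\sigma)$, because the minimum is concave in $A$ and $\E A=0$. So in this case the law of the columns plays no role:
\begin{equation}\label{centred}
\Delta(B,o)=\Big(\E\min_{b\in B}\big\{\sqrt n\,|b|+\ip gb\big\}\Big)_+ .
\end{equation}

We use two theorems of Klartag \cite{K}. An isotropic log-concave vector in $\R^n$, $n\ge2$, has density at most $(C\log n)^n$. It also satisfies the Poincar\'e inequality
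\begin{equation}\label{poincare}
\Var h\le\ell\,\E|\nabla h|^2,\qquad\ell:=C\log n ,
\end{equation}
for locally Lipschitz $h$. Inequality \eqref{poincare} holds with the same constant for functions of several independent such vectors. It has the standard consequences
\begin{align}
\|h-\E h\|_p&\le C_p\sqrt\ell\,\big\||\nabla h|\big\|_p&&\text{for }p\ge2,\label{moments}\\
\PP(|h-\E h|>t)&\le Ce^{-c't/\sqrt\ell}&&\text{for $1$-Lipschitz }h.\label{tails}
\end{align}
See \cite{BGVV} for the basic facts on log-concave vectors, including Borell's lemma.

\begin{lem}\label{norms}
Let $Y$ be an $n\times k$ matrix with independent isotropic log-concave columns, where $k\le n^2$. Then $\E\|Y\|^2\le C(n+k)\log^3n$. If $k\le n$, we can write $Y=\sqrt n\,V+\Xi$ with $V^TV=I_k$ and $\E\|\Xi\|^2\le k(C\log n)^C$.
\end{lem}

\begin{proof}
For independent random vectors $z_i\in\R^d$, Rudelson's inequality in the form given in \cite{T} reads
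\[
\E\Big\|\sum z_i\otimes z_i\Big\|\le2\Big\|\sum\E z_i\otimes z_i\Big\|+C\log(ed)\,\E\max|z_i|^2 .
\]
For at most $n^2$ log-concave vectors, Borell's lemma gives $\E\max|z_i|^2\le C\log^2n\,\max\E|z_i|^2$. The first claim follows.

Let $k\le n$ and $I\subset\{1,\dots,k\}$, and let $Y_I$ consist of the columns indexed by $I$. Condition on $Y_I$ and apply the same inequality to $z_j=Y_I^TY_j$, $j\notin I$. This gives
\[
\E\|Y_I^TY_{I^c}\|^2\le Ck\log^3n\,\E\|Y_I\|^2\le Ckn\log^6n .
\]
The off-diagonal part of $Y^TY$ is four times the average over all $I$ of the matrices $Y_I^TY_{I^c}$, padded with zeros. The diagonal is controlled by \eqref{tails}, applied to $|Y_j|$. Hence $\E\|Y^TY-nI\|\le\sqrt{kn}\,(C\log n)^C$. Take $V$ from the polar decomposition of $Y$. Then
\[
\|\Xi\|=\|(Y^TY)^{1/2}-\sqrt n\,I\|\le\|Y^TY-nI\|/\sqrt n .
\]
Since $\|\Xi\|$ is a $1$-Lipschitz function of $Y$, inequality \eqref{poincare} finishes the proof.
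\end{proof}

\begin{note}
For the rest of Section 2, $\tau>0$ is a small absolute constant, $\beta:=n^\tau$, $c_0:=\tau/8$, and $n$ is large. We write $p\lesssim q$ if $p\le C(\beta\log n)^Cq$ with $C$ independent of $\tau$. Thus $N\lesssim n$ and $|y|\lesssim\sqrt n$. By Lemma \ref{norms} and \eqref{tails}, each fixed moment of $\|A\|/\sqrt n$ is $\lesssim1$.
\end{note}

\subsection{Replacing the minimum with an integral}

Put $P:=\sqrt n\,B$ and $\lambda:=\sqrt{\beta/n}$. Let $ds$ be the uniform probability measure on $P$, taken in its affine hull. For $\xi\in\R^N$, an $n\times N$ matrix $Y$, and $a\in\R^n$, define
\[
r:=\lambda Ys-a,\qquad W(s):=\tfrac12|s|^2+\ip\xi s+\tfrac12|r|^2,\qquad f(\xi,Y,a):=-\log\int_Pe^{-W}ds .
\]
Let $\M$ and $\Cov$ denote the mean and covariance under the probability measure proportional to $e^{-W}ds$.

Under this measure, the pair $(s,r)$ lies in an affine subspace, and its density there is log-concave with respect to a standard Gaussian measure. The Brascamp--Lieb variance inequality \cite{BL} therefore gives
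\begin{equation}\label{gibbs}
\M(h-\M h)^2\le\M\big(|\nabla_sh|^2+|\nabla_rh|^2\big)\qquad\text{for }h=h(s,r).
\end{equation}
In particular, \eqref{moments} holds for $\M$ with $\ell=1$. The same inequality gives $\Cov(s)\preceq(I+\lambda^2Y^TY)^{-1}$. Hence $\nabla_a^2f=I-\Cov(r)$ is positive definite.

Shrink $P$ by the factor $1/n$ towards the minimizer of $W$, and integrate only over the smaller set. By convexity,
\begin{equation}\label{softmin}
\min_PW\le f\le\min_PW+N\log n+\frac1n\big(\max_PW-\min_PW\big).
\end{equation}

Now put $R:=\E\|A\|+|y|+\sqrt n\lesssim\sqrt n$, and fix $v\in\R^n$ with $|v|\le R$. Let $G$ be an $n\times N$ standard Gaussian matrix with columns $G_j$, independent of $A$. For $\varphi\in[0,\pi/2]^N$, define
\[
\xi_j:=\frac\beta{\sqrt n}\ip v{X_j},\qquad Y_j:=X_j\sin\varphi_j+G_j\cos\varphi_j,
\]
\[
F(\varphi,a):=\E f(\xi,Y,a),\qquad\Phi_v(\varphi):=\min_{a\in\R^n}F(\varphi,a).
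\]
The columns $Y_j$ of $Y$ are isotropic and log-concave, and the pairs $(\xi_j,Y_j)$ are independent. Note that $\xi$ does not depend on $\varphi$, and that $\|\xi_j\|_2\lesssim1$.

All derivatives of $f$ grow at most polynomially, so $F$ is smooth. It is also coercive in $a$, with positive definite Hessian. Its minimizer $a(\varphi)$ is therefore unique and smooth, and it is characterized by
\begin{equation}\label{recentre}
\E\M r=o .
\end{equation}
Consequently $|a(\varphi)|\le\sqrt\beta\,\E\|Y\|\lesssim\sqrt n$, and $\partial_j\Phi_v(\varphi)=\partial_{\varphi_j}F(\varphi,a(\varphi))$. We write $\varphi^1:=(\pi/2,\dots,\pi/2)$.

\begin{lem}\label{ends}
We have $\Phi_v(o)=\E f(\xi,G,o)$, and
\[
\E f\big(o,A,\sqrt\beta\,y\big)=\max_{|v|\le R}\Big\{\Phi_v(\varphi^1)-\beta\ip vy-\tfrac\beta2|v|^2\Big\}.
\]
\end{lem}

\begin{proof}
The function $F(o,\cdot)$ is even and convex, which gives the first claim. Write $s=\sqrt n\,b$ and complete the square:
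\[
\tfrac\beta2|Ab-y|^2=\ip\xi s+\tfrac\beta2|Ab-y-v|^2-\beta\ip vy-\tfrac\beta2|v|^2 .
\]
It follows that
\[
\E f\big(o,A,\sqrt\beta\,y\big)=F\big(\varphi^1,\sqrt\beta(y+v)\big)-\beta\ip vy-\tfrac\beta2|v|^2
\]
for every $v$, and that the measure defining $\M$ in this identity does not depend on $v$. This proves the inequality ``$\ge$''. For $v=\E\M(Ab-y)$ we have $|v|\le R$, and $a=\sqrt\beta(y+v)$ satisfies \eqref{recentre}. So there is equality for this $v$.
\end{proof}

\subsection{Moving one column}

The next lemma is the central estimate. It rests on \eqref{recentre}.

\begin{lem}\label{one}
For each $\varphi$ there are numbers $w_j\ge1$ such that
\[
\sum_{j=1}^Nw_j^2\lesssim n\qquad\text{and}\qquad|\partial_j\Phi_v(\varphi)|\lesssim n^{-1/8}w_j^6\quad\text{for all }j.
\]
\end{lem}

\begin{proof}
Fix $\varphi$, and keep $a=a(\varphi)$ fixed throughout.

\emph{Step 1: moments.} Let $e=(e',e'')$ be a unit vector in $\R^N\times\R^n$. The derivative of $\M\ip e{(s,r)}$ with respect to $(\xi,Y)$, in the direction $(\eta,T)$, equals
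\[
\lambda\M\ip{e''}{Ts}-\Cov\big(\ip e{(s,r)},\ \ip\eta s+\lambda\ip r{Ts}\big).
\]
We have $|s|\le\sqrt n$ and $|r|\lesssim\sqrt n+\|Y\|$. By \eqref{gibbs} and the Cauchy--Schwarz inequality, the absolute value of this derivative is
\begin{equation}\label{sensitivity}
\lesssim|\eta|+\big(1+\|Y\|/\sqrt n\big)\|T\|_{\HS}.
\end{equation}

Fix $j$. For $t\in\R$ and $x\in\R^n$, replace the pair $(\xi_j,Y_j)$ by $(t,x)$. Let $\E_{t,x}$ be the resulting expectation, taken first under $\M$ and then over the pairs $(X_i,G_i)$, $i\ne j$. Put
\[
\omega(t,x):=1+|x|/\sqrt n+|\E_{t,x}s_j|+|\E_{t,x}r| .
\]
The deviation of $\ip e{(s,r)}$ from its $\M$-mean is controlled by \eqref{gibbs}. The deviation of this $\M$-mean from the $\E_{t,x}$-mean is controlled by \eqref{moments} and \eqref{sensitivity}. Hence
\begin{equation}\label{six}
\big(\E_{t,x}|s_j|^6\big)^{1/6}+\sup_{\theta\in S^{n-1}}\big(\E_{t,x}|\ip\theta r|^6\big)^{1/6}\lesssim\omega(t,x).
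\end{equation}

Define $w_j:=\E\,\omega(\xi_j,Y_j)$. By \eqref{sensitivity}, we have $|\partial_t\omega|\lesssim1$ and $|\nabla_x\omega|\lesssim1+|x|/\sqrt n$. So \eqref{moments} gives, for each fixed $p$,
\begin{equation}\label{omega}
\|\omega(\xi_j,Y_j)\|_p\lesssim w_j,\qquad\|\omega(t,Y_j)\|_p\lesssim w_j+|t| .
\end{equation}
The vectors $\E_{\xi_j,Y_j}r$, $1\le j\le N$, are the conditional expectations of $r$ given independent pairs, and $r$ has mean zero by \eqref{recentre}. Bessel's inequality yields
\[
\sum_j\E\big|\E_{\xi_j,Y_j}r\big|^2\le\E\M|r|^2\lesssim n .
\]
Also $\sum_j\E|\E_{\xi_j,Y_j}s_j|^2\le\E\M|s|^2\le n$. Therefore $\sum w_j^2\lesssim n$.

\emph{Step 2: derivatives.} Let $u(t,x):=\E_{t,x}f$, and let $\nabla$ denote differentiation in $x$. We have $\partial_tW=s_j$, $\nabla W=\lambda s_jr$, and $\nabla^2W=\lambda^2s_j^2I$. Writing $Z:=s_jr-\M(s_jr)$, we get
\begin{gather*}
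\nabla u=\lambda\E_{t,x}(s_jr),\qquad\partial_t\nabla u=-\lambda\E_{t,x}(s_jZ),\\
\nabla^2u=\lambda^2\E_{t,x}\big(s_j^2I-Z\otimes Z\big),\qquad
\nabla^3u=\lambda^3\E_{t,x}\big(Z^{\otimes3}-3\,\mathrm{Sym}(I\otimes s_j^2Z)\big).
\end{gather*}
By \eqref{six}, each marginal $\ip\theta Z$ has $L^3$ norm $\lesssim\omega^2$. Thus $\E_{t,x}|Z|^3\lesssim n^{3/2}\omega^6$. If $Z'$ is an independent copy of $Z$, then
\[
\big\|\E_{t,x}Z^{\otimes3}\big\|_{\HS}^2=\E\ip Z{Z'}^3\lesssim\omega^6\,\E|Z'|^3\lesssim n^{3/2}\omega^{12}.
\]
In the remaining terms we test against unit vectors, use \eqref{six}, and bound the Hilbert--Schmidt norm of a matrix by $\sqrt n$ times its operator norm. Since $\lambda\lesssim n^{-1/2}$, the outcome is
\begin{equation}\label{derivs}
|\nabla u|+|\partial_t\nabla u|+\|\nabla^2u\|_{\HS}\lesssim n^{-1/2}\omega^4,\qquad\|\nabla^3u\|_{\HS}\lesssim n^{-3/4}\omega^6 .
\end{equation}

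\emph{Step 3: cancellation.} Put $\dot Y_j:=X_j\cos\varphi_j-G_j\sin\varphi_j$. Then
\[
\partial_j\Phi_v(\varphi)=\E\,Q(\xi_j),\qquad\text{where}\quad Q(t):=\ip{\nabla u(t,Y_j)}{\dot Y_j}.
\]
First let $t$ be deterministic. Write
\[
\nabla u(t,Y_j)=q+HY_j+\varrho,\qquad q:=\E\nabla u(t,Y_j),\quad H:=\E\nabla^2u(t,Y_j).
\]
As a function of $Y_j$, both $\varrho$ and its derivative have mean zero. Two applications of \eqref{poincare}, together with \eqref{omega} and \eqref{derivs}, give
\[
\big\||\varrho|\big\|_2\lesssim n^{-3/4}(w_j+|t|)^6 .
\]
Next, $\|\ip q{\dot Y_j}\|_2=|q|$. Since $\E\,Y_j\otimes\dot Y_j=0$, the quadratic form $\ip{HY_j}{\dot Y_j}$ has mean zero, and \eqref{poincare} bounds its variance by $2\ell\|H\|_{\HS}^2$. So these two terms have $L^2$ norm $\lesssim n^{-1/2}(w_j+|t|)^4$. Using $\||\dot Y_j|\|_4\le C\sqrt n$ and H\"older's inequality, we find that for every event $\Omega$,
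\begin{equation}\label{Qt}
\E\big(|Q(t)|\mathbf 1_\Omega\big)\lesssim n^{-1/4}(w_j+|t|)^6\,\PP(\Omega)^{1/4}.
\end{equation}

It remains to substitute $t=\xi_j$. For $0<\delta\le1$,
\[
|Q(\xi_j)|\le\frac1{2\delta}\int_\R|Q(t)|\mathbf 1_{\{|t-\xi_j|\le\delta\}}\,dt+\delta\sup_{|t-\xi_j|\le1}|Q'(t)| .
\]
By \eqref{omega} and \eqref{derivs}, the supremum has expectation $\lesssim w_j^4$. The variable $\xi_j$ has exponential tails at a scale $\lesssim1$. So by \eqref{Qt}, the integral has expectation $\lesssim n^{-1/4}w_j^6$. Choose $\delta=n^{-1/8}$.
\end{proof}

\subsection{Replacing all of the columns}

Lemma \ref{one} is of no use for the few columns with large $w_j$. As in \cite{OT}, we treat such columns separately, by rotation invariance.

\begin{lem}\label{few}
If $\varphi$ has at most $k\le n$ nonzero coordinates, then $|\Phi_v(\varphi)-\Phi_v(o)|\lesssim\sqrt{nk}$.
\end{lem}

\begin{proof}
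Let $J$ be a set of $k$ indices containing the support of $\varphi$. Write $Y_J=\sqrt n\,V+\Xi$ as in Lemma \ref{norms}, and let $\widetilde Y$ be $Y$ with $Y_J$ replaced by $\sqrt n\,V$. For $|a|\lesssim\sqrt n$, this replacement changes $W$ uniformly by $\lesssim(\sqrt n+\|Y\|+\|\Xi\|)\|\Xi\|$. So it changes $F(\varphi,a)$ by $\lesssim\sqrt{nk}$.

Let $h(a)$ be the expectation of $f(\xi,\widetilde Y,a)$ over the Gaussian columns outside $J$, with $\xi$ and $V$ fixed. We have $f(\xi,UY,Ua)=f(\xi,Y,a)$ for every orthogonal $U$. This has two consequences. First, $h(o)$ does not depend on $V$, so $\bar h:=\E h(o)$ depends on $J$ but not on $\varphi$. Second, the convex function $h$ is invariant under reflection in the range of $V$, so $h(a)\ge h(VV^Ta)$.

For deterministic $a$ with $|a|\lesssim\sqrt n$, we have $|h(VV^Ta)-h(o)|\lesssim\sqrt n\,|V^Ta|$ and
\[
\E|V^Ta|\le n^{-1/2}\big(\E|Y_J^Ta|+|a|\,\E\|\Xi\|\big)\lesssim\sqrt k .
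\]
Therefore $\bar h-F(\varphi,a(\varphi))\lesssim\sqrt{nk}$, while $F(\varphi,o)-\bar h\lesssim\sqrt{nk}$. This shows that $|\Phi_v(\varphi)-\bar h|\lesssim\sqrt{nk}$. The same estimate holds for $\varphi=o$.
\end{proof}

\begin{lem}\label{all}
We have $|\Phi_v(\varphi^1)-\Phi_v(o)|\lesssim n^{95/96}$.
\end{lem}

\begin{proof}
By Lemma \ref{one}, there are $\vartheta>0$ and $k$, with $\vartheta\lesssim n^{-1/16}$ and $k\lesssim n^{47/48}$, such that at each $\varphi$ we have $|\partial_j\Phi_v|\le\vartheta$ for all but $k$ indices. Indeed, it is enough to discard the indices with $w_j>n^{1/96}$. For small $\tau$ we have $k\le n$.

Fix a sign, and let $\varphi^*$ minimize $\pm\Phi_v(\varphi)+2\vartheta\sum\varphi_j$ over $[0,\pi/2]^N$. If $\varphi_j^*>0$, then $\pm\partial_j\Phi_v(\varphi^*)\le-2\vartheta$. So $\varphi^*$ has at most $k$ nonzero coordinates. By minimality,
\[
\pm\Phi_v(\varphi^*)\le\pm\Phi_v(\varphi^1)+\pi\vartheta N .
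\]
Apply Lemma \ref{few} to $\varphi^*$, for each of the two signs.
\end{proof}

\subsection{The Gaussian case}

Write $d:=\dist(y,AB)$. Combine Lemmas \ref{ends} and \ref{all}, apply \eqref{softmin} at both ends, and divide by $\beta$. Since $|s|^2\le n$, the total error is at most
\[
C\beta^{-1}N\log n+C(\beta\log n)^Cn^{95/96}.
\]
We fix $\tau$ so small that this is $O(n^{1-\tau/2})$. Then
\begin{equation}\label{reduced}
\tfrac12\E d^2=\max_{|v|\le R}\Big\{\E\,S_v-\tfrac12|v|^2\Big\}+O(n^{1-\tau/2}),
\end{equation}
where
\[
S_v:=\min_{b\in B}\Big\{\ip v{Ab-y}+\tfrac12|Gb|^2\Big\}.
\]

Let $g'$ be an independent standard Gaussian vector in $\R^n$, and put
\[
S_v':=\min_{b\in B}\Big\{\ip v{Ab-y}+\tfrac12\big(|g'|\,|b|+\ip gb\big)_+^2\Big\}.
\]
We use the convex Gaussian min-max theorem \cite{TOH}. It compares a convex-concave problem $\min_b\max_\theta\{\ip\theta{Gb}+\psi(b,\theta)\}$ over compact convex sets with the problem in which $\ip\theta{Gb}$ is replaced by $|b|\ip{g'}\theta+|\theta|\ip gb$. Around any constant, the two-sided tail of the first value is at most twice that of the second. We apply it conditionally on $A$, with $\psi=\ip v{Ab-y}-|\theta|^2/2$ and with $\theta$ in a ball whose radius tends to infinity. This gives
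\[
\E|S_v-\mu|\le2\,\E|S_v'-\mu|\qquad\text{for every }\mu\in\R .
\]

Replacing $|g'|$ by $\sqrt n$ changes $S_v'$ by $\lesssim\sqrt n$ in $L^1$. By the minimax theorem, the resulting quantity is $\max_{\sigma\ge0}\{\chi(\sigma)-\sigma^2/2\}$, where $\chi(\sigma)$ is the minimum whose expectation defines $\Psi(v,\sigma)$. The function $\chi$ is $(\sqrt n+|g|)$-Lipschitz in $\sigma$, and $(|v|+\sigma)$-Lipschitz in $(A,g)$. Outside the exponentially unlikely event $|g|>2\sqrt N$, only $\sigma\le3\sqrt N$ matters. Apply \eqref{tails} at the integers in this range, take a union bound, and choose $\mu=\max_\sigma\{\Psi(v,\sigma)-\sigma^2/2\}$. We obtain
\[
\Big|\E\,S_v-\max_{\sigma\ge0}\big\{\Psi(v,\sigma)-\tfrac12\sigma^2\big\}\Big|\lesssim\sqrt n .
\]

By homogeneity, the maximum of $\Psi(v,\sigma)-\frac12(|v|^2+\sigma^2)$ is $\frac12\Delta(B,y)^2$, and it is attained at a point of norm $\Delta(B,y)$. Fixing any $b\in B$ in the definition of $\Psi$ shows that $\Delta(B,y)\le|y|+\sqrt n\le R$. So \eqref{reduced} becomes
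\[
\E d^2=\Delta(B,y)^2+O(n^{1-\tau/2}).
\]
Finally, $d$ is a $1$-Lipschitz function of $A$. By \eqref{poincare}, $|\E d-\Delta(B,y)|\le Cn^{1/2-\tau/4}$. Theorem \ref{main} now follows from \eqref{tails}. \qed

\section{Points and Sections of Convex Bodies}

From now on, $X_1,X_2,\dots$ are independent copies of a log-concave vector $X$ in $\R^n$, and $P_N=\conv(X_1,\dots,X_N)$. The function $D$ is defined by \eqref{D}.

\begin{thm}\label{threshold}
There are absolute constants $c>0$ and $n_0$ such that the following holds for $n\ge n_0$ and every $x\in\R^n$ with $D(x)\ge n^{-c}$.
\begin{itemize}
\item If $N\ge(1+n^{-c})\,n/D(x)$, then $\PP(x\in\operatorname{int}P_N)\ge1-\exp(-n^{1/4})$.
\item If $N\le(1-n^{-c})\,n/D(x)$, then $\PP(x\in P_N)\le\exp(-n^{1/4})$.
\end{itemize}
Moreover, $D(x)\le1/2$, with equality if and only if $x=\E X$.
\end{thm}

The statement is affinely invariant, so we assume that $X$ is isotropic. Each marginal $\ip\theta X$, $\theta\in S^{n-1}$, then has density at most $1$.

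\begin{lem}\label{Dlemma}
We have $D(x)\le1/2$, with equality only at $x=o$. If $D(x)>0$, then
\[
|x|\le C/\sqrt{D(x)}\qquad\text{and}\qquad\E\ip v{X-x}_+^2\ge c'D(x)^3|v|^2\quad\text{for all }v .
\]
The infimum in \eqref{D} is then attained at some $v_*$ with $|v_*|\le C/D(x)$.
\end{lem}

\begin{proof}
The convex function of $v$ in \eqref{D} equals $1/2$ at $v=o$, and its gradient there is $-2x\,\E\Gamma_+$. This proves the first claim. For the second, take $v=x/|x|$ and use $(t-h)_+^2\le t^4/h^2$ for $h>0$.

Now let $|v|=1$, $Z=\ip v{X-x}$, $q=\E Z_+^2$, and $t>0$. We have
\[
(\Gamma+tZ)_+\le\Gamma_+\mathbf 1_{\{Z>-\Gamma/t\}}+tZ_+,\qquad\PP(Z>-h)\le h+1/t+qt^2\quad\text{for }h\ge0 .
\]
Hence $D(x)\le C/t+Ct^2q$. Choosing $t=2C/D(x)$ gives $q\ge c'D(x)^3$. By Jensen's inequality, the expectation in \eqref{D} is therefore at least $c'D(x)^3|v|^2$, which proves the last claim.
\end{proof}

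Theorem \ref{main} produces approximate linear relations among the points. The next lemma, a standard net argument, lets us pass to exact ones. Put $\Lambda:=\sqrt{N/n}\,\log^2n$.

\begin{lem}\label{net}
Let $0<\alpha<1$, $n\ge n_0(\alpha)$, $n\le N\le n^2$, and $\kappa:=\Lambda^{-C/\alpha}$. Fix $0\le k\le N$. With probability at least $1-2\exp(-\sqrt n)$, both of the following hold.
\begin{itemize}
\item[(a)] If $n\le(1-\alpha)N$, then $\sum_j|\ip\theta{X_j}-t|\ge\kappa N$ for all $\theta\in S^{n-1}$ and $t\in\R$.
\item[(b)] If $k\le(1-\alpha)n$, then $|Ab|\ge\kappa\sqrt n$ for all $b\in S^{N-1}$ with $\sum_{j>k}|b_j|\le\kappa^2\sqrt N$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{norms} and \eqref{tails}, we have $\|A\|\le\Lambda\sqrt n$ with probability at least $1-\exp(-\sqrt n)$. We work on this event.

(a) Since $\sum|\ip\theta{X_j}|\le\Lambda N$, only $|t|\le2\Lambda$ matters. For fixed $(\theta,t)$, the sum in (a) is at most $2\kappa N$ with probability at most $(4\kappa N)^N/N!\le(4e\kappa)^N$. Take a net of mesh $\kappa/(2\Lambda)$ in $\theta$ and $\kappa/2$ in $t$. It has at most $(C\Lambda/\kappa)^{n+1}$ points. So (a) fails with probability at most $(C\Lambda)^N\kappa^{\alpha N/2}\le e^{-N}$.

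(b) Let $m=\lfloor n/\log n\rfloor$, and consider the unit vectors $b$ having at most $m$ nonzero coordinates with $j>k$. They lie in at most $e^{2n}$ subspaces, each of dimension at most $(1-\alpha/2)n$. For fixed $b$, the vector $Ab$ is isotropic and log-concave, so
\[
\PP\big(|Ab|\le4\kappa\sqrt n\big)\le(C\kappa\log n)^n .
\]
Take a net of mesh $\kappa/\Lambda$ in each subspace. We find that $|Ab|\ge3\kappa\sqrt n$ for all such $b$, except with probability $(C\Lambda^2)^n\kappa^{\alpha n/2}\le e^{-n}$.

Now let $b$ be as in (b). Among its coordinates with $j>k$, keep only the $m$ largest in absolute value. The discarded part has norm at most $\kappa^2\sqrt{N/m}\le\kappa^2\Lambda$. Therefore
\[
|Ab|\ge\big(3\kappa(1-\kappa^2\Lambda)-\kappa^2\Lambda^2\big)\sqrt n\ge\kappa\sqrt n . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
Write $\varepsilon=n^{-c}$ and $D=D(x)\ge\varepsilon$. The constants $C$ and $c'$ below do not depend on $c$, and we choose $c$ at the end. By monotonicity, we may take $N$ to be the integer closest to the stated bound among those satisfying it. Then $n\le N\le3n/\varepsilon$. We use Lemma \ref{net} with $\alpha=1/2$ and $k=0$, so $\kappa\ge\varepsilon^C$. In both cases, $B$ will lie in a hyperplane $\sum b_j=\gamma\sqrt N$, and we take $y=\gamma\sqrt N\,x$. Then
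\[
Ab-y=\sum_jb_j(X_j-x)\qquad\text{for all }b\in B .
\]

\emph{Above the threshold.} Here $N\ge2n$. Put $\delta=\varepsilon^4$ and $\gamma=\varepsilon^{C_1}$, where $C_1$ is a large absolute constant. Define
\[
B:=\Big\{b\in B_2^N:\ \sum b_j=\gamma\sqrt N,\ \ b_j\ge\delta\gamma/\sqrt N\ \text{ for all }j\Big\}.
\]
We claim that $\Delta(B,y)=0$. Fix $(v,\sigma)$ with $|v|^2+\sigma^2=1$, and put
\[
\zeta_j:=-\ip v{X_j-x}-\sigma g_j,\qquad p_j:=(\zeta_j)_+,\qquad S:=\|p_1\|_2 .
\]
The expression minimized in the definition of $\Psi(v,\sigma)$ is $L(b):=\sigma\sqrt n\,|b|-\ip\zeta b$.

By \eqref{D}, we have $S^2\ge\sigma^2D$. By Jensen's inequality and Lemma \ref{Dlemma}, we also have $S^2\ge c'D^3|v|^2$. Thus $S\ge c'\varepsilon^{3/2}$. Moreover $\|\zeta_1\|_4\le C/\sqrt\varepsilon$, so H\"older's inequality gives $\E p_1\ge\varepsilon^C$. Let $\Omega$ be the event
\[
(1-\varepsilon/10)S\sqrt N\le|p|\le2S\sqrt N,\qquad\sum p_j\ge\tfrac12N\,\E p_1 .
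\]
By Chebyshev's inequality, $\PP(\Omega^c)\le\varepsilon^{-C}/N$.

Let $b^0:=\gamma N^{-1/2}(1,\dots,1)\in B$. Then $\|L(b^0)\|_2\le C\gamma\sqrt{N/\varepsilon}$. On $\Omega$, put $b^1:=\gamma\sqrt N\,p/\sum p_j$. Then $|b^1|\le\gamma\varepsilon^{-C}\le1$, so $(1-\delta)b^1+\delta b^0\in B$. The assumption on $N$ gives
\[
\sigma\sqrt n\le S\sqrt{n/D}\le(1-\varepsilon/3)S\sqrt N .
\]
Since $|p|/\sum p_j\ge N^{-1/2}$, on $\Omega$ we have
\[
L(b^1)=\gamma\sqrt N\,\frac{|p|}{\sum p_j}\big(\sigma\sqrt n-|p|\big)\le-\tfrac15\gamma\varepsilon S\sqrt N .
\]
Use the point $(1-\delta)b^1+\delta b^0$ on $\Omega$, and $b^0$ on $\Omega^c$. As $L$ is convex,
\[
\Psi(v,\sigma)\le\gamma\sqrt N\Big(-c'\varepsilon^{5/2}+C\varepsilon^{-1/2}\big(\delta+\PP(\Omega^c)^{1/2}\big)\Big)\le0 .
\]
This proves the claim.

On the event of Theorem \ref{main}, there is thus a $b\in B$ with $|\sum b_j(X_j-x)|\le n^{1/2-c_0}$. Suppose that $x\notin\operatorname{int}P_N$. Then some $\theta\in S^{n-1}$ satisfies $\ip\theta{X_j-x}\ge0$ for all $j$. On the event of Lemma \ref{net}(a), we get
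\[
n^{1/2-c_0}\ge\sum_jb_j\ip\theta{X_j-x}\ge\delta\gamma\kappa\sqrt N\ge\varepsilon^C\sqrt n .
\]
This is false when $c$ is small enough.

\emph{Below the threshold.} Put $\gamma=\varepsilon^2\kappa^2$ and
\[
B:=\Big\{b\in B_2^N:\ \sum b_j=\gamma\sqrt N,\ \ b_j\ge0\ \text{ for all }j\Big\}.
\]
Note that $\gamma\le|b|\le1$ on $B$. Let $v_*$ be as in Lemma \ref{Dlemma}, and put $p_j:=(\ip{v_*}{X_j-x}-g_j)_+$. Then $\E|p|\le\sqrt{ND}\le(1-\varepsilon/2)\sqrt n$, and $|p|$ is $(1+|v_*|)$-Lipschitz in $(A,g)$. By \eqref{poincare},
\begin{align*}
\Psi(-v_*,1)&\ge\E\min_{b\in B}|b|\big(\sqrt n-|p|\big)\\
&\ge\gamma\big(\sqrt n-\E|p|\big)-\E\big(|p|-\sqrt n\big)_+\ge\tfrac12\gamma\varepsilon\sqrt n-C\sqrt\ell/\varepsilon .
\end{align*}
Hence $\Delta(B,y)\ge\varepsilon^C\sqrt n>n^{1/2-c_0}$ for small $c$. On the event of Theorem \ref{main}, it follows that $y\notin AB$.

Suppose that $x\in P_N$. Then some unit vector $b$ with nonnegative coordinates satisfies $Ab=x\sum b_j$. If $\sum b_j\ge\gamma\sqrt N$, a multiple of $b$ belongs to $B$ and is mapped to $y$, which we have just excluded. Otherwise $|Ab|\le\gamma\sqrt N\,|x|<\kappa\sqrt n$, which is excluded on the event of Lemma \ref{net}(b).

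In both cases, the exceptional events have total probability at most $\exp(-n^{1/4})$.
\end{proof}

We return to the setting of \eqref{sections}. The case $k=0$ below is Wendel's threshold for an arbitrary convex body.

\begin{cor}\label{cor-sec}
Let $K\subset\R^n$ be a convex body with centroid at the origin, and let $X$ be uniform on $K$. Let $E$ be a $k$-dimensional subspace with $d:=n-k\ge n_0$. Each of the following holds with probability at least $1-\exp(-d^{1/4})$.
\begin{itemize}
\item If $N\le2d-3d^{1-c}$, then $P_N\cap E=\emptyset$.
\item If $N\ge2d+3d^{1-c}$, then $E$ meets the interior of $P_N$.
\item If $N\ge2d+3d^{1-c}$ and $\theta\in E\cap S^{n-1}$ is fixed, then both $P_N\cap E\cap\theta^+$ and $P_N\cap E\cap(-\theta)^+$ have positive $k$-dimensional volume.
\end{itemize}
\end{cor}

\begin{proof}
Orthogonal projections of $X$ are log-concave and have mean zero, so for them $D(o)=1/2$. For the first two claims, apply Theorem \ref{threshold} to the projection onto $E^\perp$. For the third, project onto $\operatorname{span}(\theta,E^\perp)$, as in \cite{MSZ}. If the origin is interior to the projection of $P_N$, then so are $\pm t\theta$ for small $t>0$. These two points are projections of interior points of $P_N$, which necessarily lie in $E$.
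\end{proof}

\begin{cor}\label{cor-simplex}
If $X$ is log-concave in $\R^n$ and $n\ge n_0$, then
\[
2^{-n}\exp(-Cn^{1-c})\le\PP(\E X\in P_{n+1})\le2^{-n}.
\]
\end{cor}

\begin{proof}
We may assume that $\E X=o$ and $c\le1/2$. Wagner and Welzl \cite{WW} proved that there is a function $h$ on $[0,1]$ such that $0\le h(t)\le\frac{n+1}2\min(t,1-t)^n$ and
\begin{equation}\label{hfunction}
\PP(o\in P_N)=2\binom N{n+1}\int_0^1t^{N-n-1}h(t)\,dt\qquad\text{for all }N>n .
\end{equation}
The upper bound is the case $N=n+1$.

For the lower bound, take $N=\lceil2n+2n^{1-c}\rceil$, so that $\PP(o\in P_N)\ge1/2$. Put $\delta=(N-2n)/N+N^{-1/2}$. The contribution of $t\ge1/2+\delta$ to \eqref{hfunction} is at most the probability that a $\mathrm{Beta}(N-n,n+1)$ variable exceeds $1/2+\delta$. By Chebyshev's inequality, this is at most $1/4$. Bounding the rest of the integral, we get
\[
\tfrac14\le2^N\big(\tfrac12+\delta\big)^{N-n-1}\,\PP(o\in P_{n+1})\le2^{n+1}e^{2\delta N}\,\PP(o\in P_{n+1}). \qedhere
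\]
\end{proof}

\begin{rem}
The constant $c$ given by our proof is small. For symmetric bodies, \eqref{wendel} shows that the transition has width of order $\sqrt n$. We have not proved this for general bodies. Nor do we know whether the factor $\exp(-Cn^{1-c})$ in Corollary \ref{cor-simplex} can be replaced by an absolute constant.
\end{rem}

\section{Faces of Random Polytopes}

For $0<\rho\le1$, define
\[
\psi(\rho):=\min_{t\in\R}\Big\{\rho(1+t^2)+(1-\rho)\,\E(\Gamma-t)_+^2\Big\}.
\]
Observe that $\psi(\rho)\ge\rho$, and that $\psi(\rho)\to0$ as $\rho\to0$. The equation $\psi(k/N)=n/N$ describes the weak neighbourliness threshold of \cite{VS,DT1}.

\begin{thm}\label{faces}
Let $0<\varepsilon<1/2$, $n\ge n_0(\varepsilon)$, $\varepsilon N\le n\le(1-\varepsilon)N$, and $1\le k<N$. For every log-concave $X$ in $\R^n$, each of the following holds with probability at least $1-\exp(-n^{1/4})$.
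\begin{itemize}
\item If $\psi(k/N)\le n/N-\varepsilon$, then $\conv(X_1,\dots,X_k)$ is a $(k-1)$-dimensional face of $P_N$.
\item If $\psi(k/N)\ge n/N+\varepsilon$, then no proper face of $P_N$ contains all of $X_1,\dots,X_k$.
\end{itemize}
\end{thm}

\begin{proof}
Assume that $X$ is isotropic. We use Lemma \ref{net} with $\alpha=\varepsilon$, so $1/\kappa$ is at most a power of $\log n$, with an exponent depending on $\varepsilon$. Let $\Pi$ be the metric projection onto the cone
\[
\mathcal C:=\Big\{b\in\R^N:\ \sum b_j=0,\ \ b_j\ge0\ \text{ for }j>k\Big\},
\]
and put $w:=\E|\Pi g|$. Since $|\Pi g|$ is the distance from $g$ to the polar cone,
\[
|\Pi g|^2=\min_{t\in\R}h(t),\qquad h(t):=\sum_{j\le k}(g_j-t)^2+\sum_{j>k}(g_j-t)_+^2 .
\]
Let $t_0$ minimize $\E h$, so that $\E h(t_0)=N\psi(k/N)$. We have $h''\ge2k$, so $\min h\ge h(t_0)-h'(t_0)^2/(4k)$. Also $\E h'(t_0)=0$, $\Var h'(t_0)\le4N$, and $\Var|\Pi g|\le1$. Therefore
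\begin{equation}\label{width}
N\psi(k/N)-N/k-1\le w^2\le N\psi(k/N).
\end{equation}

Suppose that $\psi(k/N)\le n/N-\varepsilon$. Then $k\le(1-\varepsilon)n$ and $w\le\sqrt n-\varepsilon\sqrt N/2$. Put
\[
B:=\Big\{b\in\mathcal C\cap B_2^N:\ \sum_{j>k}b_j\ge\kappa^2\sqrt N\Big\}.
\]
On $B$ we have $\kappa^2\le|b|\le1$. If $B$ is nonempty, \eqref{centred} gives
\[
\Delta(B,o)\ge\E\min_{b\in B}|b|\big(\sqrt n-|\Pi(-g)|\big)\ge\tfrac12\kappa^2\varepsilon\sqrt N-1>n^{1/2-c_0}.
\]
By Theorem \ref{main}, no vector of $B$ lies in $\ker A$. By Lemma \ref{net}(b), neither does any other unit vector of $\mathcal C$. So $\ker A\cap\mathcal C=\{o\}$. This says that $X_1,\dots,X_k$ are affinely independent, and that their affine hull misses $\conv(X_{k+1},\dots,X_N)$. Strict separation now shows that they span a face.

Suppose that $\psi(k/N)\ge n/N+\varepsilon$. Then $k/N$ is bounded below in terms of $\varepsilon$, and \eqref{width} gives $w\ge\sqrt n+\varepsilon\sqrt N/4$ for large $n$. Let $e\in\mathcal C$ be the unit vector that is constant on $\{j\le k\}$ and on $\{j>k\}$. Its coordinates with $j>k$ are at least $\sqrt k/N$. Put $\gamma=\varepsilon/4$ and
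\[
B:=\gamma e+(1-\gamma)(\mathcal C\cap B_2^N).
\]
By \eqref{centred}, $\Delta(B,o)\le(\sqrt n-(1-\gamma)w)_+=0$. So Theorem \ref{main} provides a $b\in B$ with $|Ab|\le n^{1/2-c_0}$.

If a proper face contained $X_1,\dots,X_k$, there would be $\theta\in S^{n-1}$ and $t\in\R$ with $\ip\theta{X_j}\le t$ for all $j$, and with equality for $j\le k$. Since $\sum b_j=0$, Lemma \ref{net}(a) would give
\[
n^{1/2-c_0}\ge-\ip\theta{Ab}=\sum_{j>k}b_j\big(t-\ip\theta{X_j}\big)\ge\gamma\kappa\sqrt k .
\]
This is false for large $n$.
\end{proof}

\begin{rem}
Let $f_{k-1}(P_N)$ be the number of $(k-1)$-dimensional faces of $P_N$. Since $P_N$ is almost surely simplicial, $\E f_{k-1}(P_N)/\binom Nk$ tends to $1$ in the first case of Theorem \ref{faces}, and to $0$ in the second. The convergence is uniform over all convex bodies from which the points may be drawn.
\end{rem}

\begin{thebibliography}{ALPT}

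\bibitem[ALPT]{ALPT} {\sc R.~Adamczak, A.E.~Litvak, A.~Pajor, and N.~Tomczak-Jaegermann}, {\em Restricted isometry property of matrices with independent columns and neighborly polytopes by random sampling}, Constr. Approx. {\bf 34} (2011), 61--88.

\bibitem[BM]{BM} {\sc J.~Barbier and N.~Macris}, {\em The adaptive interpolation method: a simple scheme to prove replica formulas in Bayesian inference}, Probab. Theory Related Fields {\bf 174} (2019), 1133--1185.

\bibitem[BLM]{BLM} {\sc M.~Bayati, M.~Lelarge, and A.~Montanari}, {\em Universality in polytope phase transitions and message passing algorithms}, Ann. Appl. Probab. {\bf 25} (2015), 753--822.

\bibitem[BL]{BL} {\sc H.J.~Brascamp and E.H.~Lieb}, {\em On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. {\bf 22} (1976), 366--389.

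\bibitem[BGVV]{BGVV} {\sc S.~Brazitikos, A.~Giannopoulos, P.~Valettas, and B.H.~Vritsiou}, {\em Geometry of Isotropic Convex Bodies}, American Mathematical Society, Providence, RI, 2014.

\bibitem[CS]{CS} {\sc E.J.~Cand\`es and P.~Sur}, {\em The phase transition for the existence of the maximum likelihood estimate in high-dimensional logistic regression}, Ann. Statist. {\bf 48} (2020), 27--42.

\bibitem[DT1]{DT1} {\sc D.L.~Donoho and J.~Tanner}, {\em Neighborliness of randomly projected simplices in high dimensions}, Proc. Natl. Acad. Sci. USA {\bf 102} (2005), 9452--9457.

\bibitem[DT2]{DT2} {\sc D.L.~Donoho and J.~Tanner}, {\em Observed universality of phase transitions in high-dimensional geometry, with implications for modern data analysis and signal processing}, Philos. Trans. Roy. Soc. A {\bf 367} (2009), 4273--4293.

\bibitem[DSL]{DSL} {\sc R.~Dudeja, S.~Sen, and Y.M.~Lu}, {\em Spectral universality in regularized linear regression with nearly deterministic sensing matrices}, IEEE Trans. Inform. Theory {\bf 70} (2024).

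\bibitem[G]{G} {\sc B.~Gr\"unbaum}, {\em Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. {\bf 10} (1960), 1257--1261.

\bibitem[HLO]{HLO} {\sc S.~Hayakawa, T.~Lyons, and H.~Oberhauser}, {\em Estimating the probability that a given vector is in the convex hull of a random sample}, Probab. Theory Related Fields {\bf 185} (2023), 705--746.

\bibitem[K]{K} {\sc B.~Klartag}, {\em Logarithmic bounds for isoperimetry and slices of convex sets}, Ars Inven. Anal. (2023), Paper No. 4.

\bibitem[KM]{KM} {\sc S.B.~Korada and A.~Montanari}, {\em Applications of the Lindeberg principle in communications and statistical learning}, IEEE Trans. Inform. Theory {\bf 57} (2011), 2440--2450.

\bibitem[LSX]{LSX} {\sc Y.~Liu, Q.~Sun, and G.~Xiong}, {\em The centered logarithmic Brunn--Minkowski inequality}, available at arXiv:2610.10152.

\bibitem[MS]{MS} {\sc A.~Montanari and B.~Saeed}, {\em Universality of empirical risk minimization}, Conference on Learning Theory, 2022.

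\bibitem[MSZ]{MSZ} {\sc S.~Myroshnychenko, M.~Stephen, and N.~Zhang}, {\em Gr\"unbaum's inequality for sections}, J. Funct. Anal. {\bf 275} (2018), 2516--2537.

\bibitem[OT]{OT} {\sc S.~Oymak and J.A.~Tropp}, {\em Universality laws for randomized dimension reduction, with applications}, Inf. Inference {\bf 7} (2018), 337--446.

\bibitem[TOH]{TOH} {\sc C.~Thrampoulidis, S.~Oymak, and B.~Hassibi}, {\em Regularized linear regression: a precise analysis of the estimation error}, Conference on Learning Theory, 2015, 1683--1709.

\bibitem[T]{T} {\sc J.A.~Tropp}, {\em The expected norm of a sum of independent random matrices: an elementary approach}, in High Dimensional Probability VII, Birkh\"auser, 2016, 173--202.

\bibitem[VS]{VS} {\sc A.M.~Vershik and P.V.~Sporyshev}, {\em Asymptotic behavior of the number of faces of random polyhedra and the neighborliness problem}, Selecta Math. Soviet. {\bf 11} (1992), 181--201.

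\bibitem[WW]{WW} {\sc U.~Wagner and E.~Welzl}, {\em A continuous analogue of the upper bound theorem}, Discrete Comput. Geom. {\bf 26} (2001), 205--219.

\bibitem[W]{W} {\sc J.G.~Wendel}, {\em A problem in geometric probability}, Math. Scand. {\bf 11} (1962), 109--111.

\end{thebibliography}
\end{document}
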